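\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\Sym}{Sym}

\title{Zero-cycles modulo $p$ over strictly local $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

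\begin{document}
\begin{abstract}
Let $X$ be a smooth projective variety of dimension $d$ over a $p$-adic field $k$, with $p$ odd. We prove that a single curve supports $CH_0(X_L)/p^n$ for all $n$ and all unramified extensions $L/k$, including the maximal one. This holds if $X$ has a regular proper model, hence for every surface, and it holds with no hypothesis on $X$ if $p>(2^{d+1})!$.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be a finite extension of $\Q_p$, and let $X$ be a smooth, projective, geometrically connected variety of dimension $d\geq 2$ over $k$. Away from $p$, the zero-cycles of $X$ over $k$ and over its maximal unramified extension $k^{nr}$ are controlled by the finiteness theorem of S. Saito and K. Sato \cite{SS}. At $p$ there can be no finiteness theorem over $k^{nr}$, since $CH_0(C_{k^{nr}})/p$ is infinite for every curve $C$ of positive genus. What remains is the problem of whether $CH_0(X_{k^{nr}})/p^n$ is finite dimensional, in the sense of being supported on a curve.

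We solve this problem for surfaces when $p$ is odd, and in each dimension for all but finitely many $p$. The argument uses one condition on the valuations of $X$ (assumption \ref{AS}). Section 3 is devoted to the following result.

\begin{thm}\label{main}
Suppose that $p$ is odd and that $X$ satisfies assumption \ref{AS}. Then there is a smooth projective curve $C$ over $k$, not necessarily connected, and a morphism $C\to X$, such that
\[CH_0(C_L)/p^n\longrightarrow CH_0(X_L)/p^n\]
is surjective for every $n\geq 1$ and every unramified algebraic extension $L/k$, finite or infinite.
\end{thm}

The assumption is verified in section 4.

\begin{thm}\label{cases}
Assumption \ref{AS} holds in each of the following cases.
\begin{enumerate}
\item $X$ has a regular proper model over $\OO_k$. This is always so if $d=2$.
\item $p>(2^{d+1})!$.
\end{enumerate}
\end{thm}

The bound in (2) does not depend on the degree of $X$, on its reduction, or on the ramification of $k$. In section 5 we deduce the following.

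\begin{cor}\label{strict}
Let $K$ be a finite extension of $\Q_p^{nr}$ and let $X$ be a smooth, projective, geometrically connected variety of dimension $d\geq 2$ over $K$. Suppose that $d=2$ and $p$ is odd, or that $p>(2^{d+1})!$. Then there is a smooth projective curve $C\to X$ such that the cokernel of $CH_0(C)\to CH_0(X)$ is $p$-divisible.
\end{cor}

We do not settle the case $p=2$, nor the case where $d\geq 3$, $p\leq(2^{d+1})!$ and no regular model is known.

The closest earlier work is \cite{SS}, together with its extension to varieties without a good model in \cite[Th\'eor\`eme 0.2]{CT2}, and the study of strictly local fields in \cite{EW} and \cite{KEW}. The main results of these papers have coefficients prime to $p$. Over the $p$-adic field itself, the $p$-part is the subject of a conjecture of J.-L. Colliot-Th\'el\`ene \cite{CT1}. W. Raskind and M. Spiess \cite{RS}, E. Gazaki and I. Leal \cite{GL}, and E. Gazaki and J. Rathore \cite{GR} treat products of curves, and surfaces dominated by them, under conditions on the reduction. For a single finite $L$, theorem \ref{main} amounts to the finiteness of $CH_0(X_L)/p$. Its main content is that one curve serves for all $L$.

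The proof first bounds the ramification of the closed points needed to generate $CH_0(X_L)/p$. We then show that unramified points satisfy a reciprocity law whose modulus is independent of $L$. This lets us apply the theorems of M. Kerz and S. Saito \cite{KS1}, \cite{KS2}.

Section 4 draws on several older ideas. The two counting arguments are variants of those of C. Lech \cite{Le} and D. Mumford \cite{Mu}. The treatment of a tame branch divisor by a fibration in curves follows \cite{BP} and \cite{AdJ}; the link between defectless projections and local uniformization is studied in \cite{CM}. The passage to characteristic $p$ is modeled on the field of norms of A. Scholl \cite{Sc}, and the way back uses Newton's method as in \cite{El}.

\begin{notation}
We write $\pi$ for a uniformizer of $k$ and $q$ for the order of its residue field. For a $p$-adic field $M$, $e(M)$ is its ramification index over $\Q_p$. For a closed point $x$ with residue field $M$ we put $e(x)=e(M)$. A local ring is called \emph{algebraic} over a ring $\Lambda$ if it is a localization of a $\Lambda$-algebra of finite type.
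\end{notation}

\section{Review of Definitions}

\subsection{Zero-cycles with modulus}
Let $Z$ be a smooth variety over a perfect field of characteristic $p$. Let $\overline Z$ be a normal projective compactification, and $D$ an effective Cartier divisor with support $\overline Z\setminus Z$. We consider morphisms $\varphi:\overline E\to\overline Z$ from smooth projective connected curves, with image not contained in $D$.

The group $C(\overline Z,D)$ is the quotient of $Z_0(Z)$ by the cycles $\varphi_*\dv(g)$, where $\varphi$ is the normalization of a curve in $\overline Z$ and $g\equiv 1$ mod $\varphi^*D$. A class $\psi\in H^1(Z,\Z/p)$ is \emph{bounded by $D$} if the Artin conductor of $\varphi^*\psi$ is at most $\varphi^*D$ for every $\varphi$.

\begin{thm}[Kerz--Saito]\label{KS}
\
\begin{enumerate}
\item Over a finite field of odd characteristic, every homomorphism $C(\overline Z,D)\to\Z/p$ has the form $z\mapsto\psi(\mathrm{Frob}_z)$, with $\psi$ bounded by $D$.
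\item Over $\overline{\F}_p$, suppose that $\overline Z$ is smooth of positive dimension and that $D_{red}$ has simple normal crossings. Then there is a smooth curve $E\subset Z$ such that restriction to $E$ is injective on the classes bounded by $D$.
\end{enumerate}
\end{thm}

Part (1) is the existence theorem of \cite{KS1}. Part (2) is \cite[Theorem 1.1]{KS2}, applied successively to hypersurface sections of large degree.

\subsection{Valued fields}
Unless otherwise stated, a valuation $v$ is real valued and has residue characteristic $p$. In characteristic zero we normalize $v(p)=1$. We write $F^\circ$ for the valuation ring of $F$ and $\widetilde F$ for its residue field.

We call $F$ \emph{$p$-special} if it is henselian and its absolute Galois group is pro-$p$. For a henselian field this depends only on the residue field and the value group. It passes to finite extensions and to relatively algebraically closed subfields. In a $p$-special field every element is an $N$-th power for every $N$ prime to $p$.

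\begin{rem}\label{refine}
Let $F$ be $p$-special and let $\kappa$ be the algebraic closure of $\F_p$ in $\widetilde F$. Then $\kappa$ is infinite. By the Lang--Weil estimates, every geometrically integral $\kappa$-variety has a smooth rational point.

Hence, for a finite set $S\subset\widetilde F$, there is a valuation of $\widetilde F$, possibly of higher rank, which is non-negative on $S$ and has residue field $\kappa$ on $\kappa(S)$. Its composite $w$ with $v$ will be called a \emph{refinement} of $v$. Note that $v(y)>0$ implies $w(y)>0$, and $w(y)\geq0$ implies $v(y)\geq0$.
\end{rem}

\subsection{Ultraproducts}
Let $M_i$ be a sequence of finite extensions of $k$. We fix a non-principal ultrafilter; ``almost all $i$'' and all limits in $i$ refer to it. The ultraproduct $M^*$ has a henselian valuation $v^*$ with values in the ultrapower of $\mathbb R$. By \L o\'s's theorem, a homomorphism from a $\Z_p$-algebra of finite type to $M^*$ comes from homomorphisms to almost all $M_i$. Likewise, a finite extension of $M^*$ is an ultraproduct of extensions of the same degree.

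For $\Omega$ algebraic over $M^*$ we put
\[\Omega^{fin}=\{y\in\Omega: v^*(y)\geq -n\text{ for some }n\in\mathbb N\}.\]
This is a henselian valuation ring containing $k$.

\section{The supporting curve}

\begin{conv}
In this section $p$ is odd, and $L$ denotes a finite unramified extension of $k$, with residue field $\F_L$. Each projective variety comes with a fixed projective embedding. Congruences between points refer to this embedding.
\end{conv}

\begin{lem}\label{near}
Let $Y/k$ be smooth, projective and geometrically connected, of dimension at least $2$. There is an integer $N$ with the following property. For every finite extension $M/k$ and all $y,y'\in Y(M)$ congruent modulo $p^N$, we have $[y]-[y']\in pCH_0(Y_M)$.
\end{lem}

\begin{proof}
Let $H$ be the blow-up of the diagonal in $Y\times Y$. It carries a family of subschemes of length two of $Y$. By Bertini's theorem, $H$ is covered by open sets $U$ over which this family lies in a smooth family of complete intersection curves. The difference of the two points is a section $\sigma$ of the relative Jacobian $J\to U$, and $\sigma$ vanishes on the exceptional divisor.

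Suppose that $y_i,y_i'\in Y(M_i)$ is a counterexample for $N=i$. By properness these pairs define a point of $H$ with values in $\OO=(M^*)^{fin}$. Its closed point lies on the exceptional divisor, and it factors through some $U$. Thus $\sigma\in J(\OO)$ reduces to zero.

Since $\OO$ is henselian and multiplication by $p$ is \'etale, $\sigma\in pJ(\OO)$. So for almost all $i$ the class $[y_i]-[y_i']$ is divisible by $p$ on a curve in $Y_{M_i}$, a contradiction.
\end{proof}

\begin{ass}\label{AS}
Let $F$ be a $p$-special valued extension of $k$ of transcendence degree at most $d$, and let $x\in X(F)$. We assume that there is a regular local ring $B$, algebraic over $\OO_k$, with a local $\OO_k$-homomorphism $B\to F^\circ$, such that $x$ factors through a $k$-morphism $\Spec B[1/p]\to X$.
\end{ass}

We do not require $B\to F^\circ$ to be injective, and we do not restrict the dimension of $B$.

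\subsection{Bounding the ramification}

\begin{lem}\label{surface}
Let $R$ be a regular local ring of dimension two with finite residue field, algebraic and flat over $\OO_L$. Let $\lambda\in R$ be such that $R/\lambda$ is the ring of integers of a finite extension of $L$. Let $C/L$ be the smooth projective curve with the same function field as $R$, and let $x\in C$ be the point $\lambda=0$. Suppose that every prime factor of $p$ in $R$ has multiplicity at most $\mu$. Then in $\Pic(C)/p$, the class of $x$ is a combination of points $y$ with $e(y)\leq\mu$.
\end{lem}

\begin{proof}
The ring $R$ is the local ring at a closed point $z$ of a normal projective model $\mathcal C$ of $C$. The closure $\Gamma$ of $x$ is a Cartier divisor meeting the special fiber only at $z$. Put $\mathcal C_3=\mathcal C\otimes\Z/p^3$. On the formal completion, the $p$-th power map $1+p^2\OO\to1+p^3\OO$ is bijective. By Grothendieck's existence theorem, the kernel of $\Pic(\mathcal C)\to\Pic(\mathcal C_3)$ therefore lies in $p\Pic(\mathcal C)$.

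The scheme $\mathcal C_3$ has no embedded points. Write it as $Y\cup Y'$, where $Y$ consists of the components through $z$ and $Y'$ of the others. Let $U\subset Y\setminus(Y'\cup\{z\})$ be the dense open set where $\mathcal C$ and $Y_{red}$ are regular. Choose a finite subscheme $T\subset Y$ with support $Y\setminus U$, containing $Y\cap Y'$ and defined by $\lambda^2$ at $z$. Trivialize $\OO(1)$ on $T$.

For large $n$ there are sections $\alpha,\beta$ of $\OO_Y(n)$ with the following properties:
\begin{itemize}
\item $\beta=1$ on $T$, while $\alpha=\lambda$ at $z$ and $\alpha=1$ on the rest of $T$;
\item both have only simple zeros on $U_{red}$.
\end{itemize}
Indeed, such sections exist on $Y_{red}\cup T$ by Bertini's theorem over finite fields with Taylor conditions \cite[Theorem 1.2]{Po}. They lift to $Y$ by Serre vanishing.

The function $\alpha/\beta$ glues with the function $1$ on $Y'$. Hence $\Gamma$ is linearly equivalent on $\mathcal C_3$ to $\dv(\beta)|_U-\dv(\alpha)|_U$. At each of these zeros, a lift of the local equation defines a regular horizontal divisor transversal to $Y_{red}$. Its ramification index is the multiplicity of $p$ along the component it meets, which is at most $\mu$. We conclude by restricting to the generic fiber.
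\end{proof}

\begin{prop}\label{ram}
Suppose that $X$ satisfies assumption \ref{AS}. There is an integer $e_0$ such that, for every $L$, the group $CH_0(X_L)/p$ is generated by the closed points $x$ with $e(x)\leq e_0$.
\end{prop}

\begin{proof}
It suffices to show that a point with large $e(x)$ is, modulo $p$, a combination of points of smaller ramification index. Suppose that closed points $x_i\in X_{L_i}$, with residue fields $M_i$, are counterexamples, and that $e(M_i)\to\infty$.

\smallskip\noindent\underline{Step 1: a common chart.}
Let $\Omega$ be the fixed field of a $p$-Sylow subgroup of the absolute Galois group of $M^*$. Let $K\supset k$ be a maximal subfield of $\Omega^{fin}$. It is algebraically closed in $\Omega$, and it maps isomorphically onto the residue field of $\Omega^{fin}$. With the standard part of $v^*$ it is a $p$-special valued field.

Let $x'\in X(K)$ be the reduction of the point $(x_i)$, and let $F$ be the algebraic closure of $k(x')$ in $K$. Assumption \ref{AS} gives a ring $B$. Choose regular parameters $s_1,\dots,s_r$ of $B$ with $p\notin(s_2,\dots,s_r)$. Then there is a relation
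\[f:=p-us_1^{\mu}-\sum_{j\geq2}g_js_j=0,\qquad u\in B^\times,\quad g_j\in B,\quad\mu\geq1.\]

Present $B$ as a quotient of a localized polynomial ring over $\Z_p$ having the $s_j$ among its variables. A lift of $f$ is part of a minimal system of generators of the kernel. Dividing by the other generators, we get $B=P/(f)$, where $p,s_1,\dots,s_r$ are regular parameters of $P$. So $P$ is essentially smooth over $\Z_p[s]$. It is therefore a localization of a ring
\[P_0=\Z_p[s,y,w,1/h]/(G),\]
where $y$ is a tuple of variables, $w$ is one variable, and $\partial G/\partial w$ divides $h$. We may assume that $u\in P_0^\times$ and $g_j\in P_0$. We may also assume that the $\OO_k$-structure and the morphism to $X$ are defined on $B_0=P_0/(f)$.

The map $B_0\to\Omega$ has values in a finite extension of $M^*$, of degree $\nu$ prime to $p$. For almost all $i$ we obtain extensions $M_i'/M_i$ of degree $\nu$ and maps $\xi_i:B_0\to M_i'$. These define points $x_i'\in X(M_i')$. By lemma \ref{near}, $x_i'$ and $x_i$ have the same class in $CH_0(X_{M_i'})/p$.

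Put $e=e(M_i')$, and measure orders by the normalized valuation of $M_i'$. The images of $y,w,1/h$ have order at least $-m_0$, where $m_0\geq1$ and $m_0/e\to0$. The images of the $s_j$ have order at least $ce$, for a constant $c>0$. Choose integers $m$ with $m/m_0\to\infty$ and $m/e\to0$. From now on we omit the index $i$. The constants implicit in $O(m_0)$ depend only on $P_0$ and $f$.

\smallskip\noindent\underline{Step 2: deforming the point.}
Let $W$ be the ring of Witt vectors of the residue field of $M'$. Let $R_1$ be the henselization of $W[t,\lambda,\theta]/(p-t^m\theta)$ at $(t,\lambda,\theta)$. It is regular, with parameters $t,\lambda,\theta$. There is a surjection $\rho:R_1\to\OO_{M'}$ sending $t$ to a uniformizer and $\lambda$ to $0$.

Lift $\xi(y)$ and $\xi(w)$ to elements $y$ and $w_0$ of $t^{-m_0}W[t]$. Lift $\xi(s_j)$ to $\sigma_j\in t^{\lfloor ce\rfloor}W[t]$. We set
\[s_1=\sigma_1+t^{2m}\lambda,\qquad s_j=\sigma_j\quad(j\geq2).\]

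Let $\Phi$ be a fixed polynomial over $\Z_p$. The element $\Phi(s,y,w_0)$ differs from $\Phi(0,y,w_0)\in t^{-O(m_0)}W[t]$ by an element of $t^{m-O(m_0)}R_1$. Moreover $p\in t^mR_1$ and $W[t]/(p,t^m)=\OO_{M'}/t^m$. We deduce two facts:
\begin{itemize}
\item if $\xi(\Phi)=0$, then $\Phi(s,y,w_0)\in t^{m-O(m_0)}R_1$;
\item if $\xi(\Phi)$ has order $O(m_0)$, then $\Phi(s,y,w_0)$ is a unit times $t^{O(m_0)}$.
\end{itemize}
The first applies to $G$, and the second to $h$ and $\partial G/\partial w$. Hensel's lemma gives a root $w\in w_0+t^{m-O(m_0)}R_1$ of $G$, and $\rho(w)=\rho(w_0)$ by uniqueness. We obtain a homomorphism $P_0\to R_1[1/t]$ lifting $\xi$.

The images of $u$, $u^{-1}$ and the $g_j$ have poles of order $O(m_0)$ along $t=0$. Consequently
\[us_1^\mu+\sum_{j\geq2} g_js_j=t^a\phi,\qquad a=2\mu m+O(m_0),\]
where $\phi\in R_1$ is congruent modulo $t$ to a unit times $\lambda^\mu$. Put $R=R_1/(\theta-t^{a-m}\phi)$. This ring is regular with parameters $t,\lambda$, and $f=0$ in $R[1/t]$. We get a morphism $\Spec R[1/p]\to X$ whose value at $\lambda=0$ is $x'$, and $R/\lambda=\OO_{M'}$.

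\smallskip\noindent\underline{Step 3: conclusion.}
As $R$ is normal, the map $\OO_k\to R[1/t]$ has values in $R$. As $R$ is henselian, it extends to $\OO_L$, compatibly with $\rho$. All these data descend from the henselization to an algebraic local ring.

In $R$ we have $p=t^a\phi$, where $\phi$ is prime to $t$ and has order at most $\mu$. So all multiplicities of $p$ are at most $\max(a,\mu)=o(e)$. Since $e\leq\nu\,e(M)$, they are smaller than $e(M)$ for almost all $i$. By lemma \ref{surface}, $\nu[x]$ is a combination of points of smaller ramification index in $CH_0(X_L)/p$. As $\nu$ is prime to $p$, this is a contradiction.
\end{proof}

\subsection{Reciprocity for unramified points}
Let $Y$ be as in lemma \ref{near}. A \emph{chart} of $Y$ is a scheme
\[\mathcal Y=\Spec\OO_k[z_1,\dots,z_n,w,1/h]/(G),\]
with $\partial G/\partial w$ dividing $h$, together with a morphism $\mathcal Y_k\to Y$ satisfying the following condition. For every $L$, the class in $CH_0(Y_L)/p$ of a point of $\mathcal Y(\OO_L)$ depends only on its reduction.

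If $Z$ is the special fiber of a chart, lifting closed points defines a homomorphism
\[\cl:Z_0(Z_{\F_L})\longrightarrow CH_0(Y_L)/p.\]

\begin{lem}\label{charts}
There are finitely many charts such that, for every $L$, each closed point of $Y_L$ with unramified residue field has its class in the image of one of the maps $\cl$.
\end{lem}

\begin{proof}
Apply N\'eron's smoothening \cite[3.1, Theorem 3]{BLR} to the closure of $Y$ in projective space over $\OO_k$. We get finitely many schemes $\mathcal Y_0$ of the above shape, mapping to this closure, to which all unramified points lift.

We now use a form of the Greenberg transform \cite{Gr}. Let $\mathcal Y$ be the base change of the \'etale map $\mathcal Y_0\to\A^n$ along the map $\A^{nN}\to\A^n$ given in each coordinate by
\[(z_0,\dots,z_{N-1})\longmapsto\sum_j\pi^jz_j^{q^N}.\]
The image in $\mathcal Y_0(\OO_L/\pi^N)$ of a point of $\mathcal Y(\OO_L)$ depends only on its reduction, and every point of $\mathcal Y_0(\OO_L/\pi^N)$ occurs. For large $N$, the lemma follows from lemma \ref{near}.
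\end{proof}

Fix a chart. Let $\overline Z$ be the normalization of the projective closure of $Z$ for the coordinates $z,w,1/h$, and let $H$ be the divisor at infinity.

\begin{prop}\label{modulus}
There is an integer $c$, independent of $L$, such that $\cl$ factors through $C(\overline Z_{\F_L},cH)$.
\end{prop}

\begin{proof}
Let $E$ be the normalization of a curve in $Z_{\F_L}$, and let $\overline E$ be its smooth completion. Write $\sum_{x\in S}m_xx$ for the pull-back of $H$. Choose an auxiliary point $x_0\in E$ and a large integer $m_{x_0}$. Put $S_0=S\cup\{x_0\}$ and $\mathfrak m=\sum_{x\in S_0}m_xx$.

It suffices to find $c$, depending only on the chart, such that $\cl(\dv g)=0$ whenever $g\equiv1$ mod $c\mathfrak m$. Indeed, by weak approximation, a function congruent to $1$ modulo $cH$ is a product of two such functions, for two different auxiliary points.

Lift $\overline E$ to a smooth projective curve $\mathcal E$ over $\OO_L$. Lift each closed point to a divisor \'etale over $\OO_L$; this lifts all divisors. Since $\mathfrak m$ has large degree, the $z_j$ lift to sections of $\OO_{\mathcal E}(\mathfrak m)$. As $\mathcal Y\to\A^n$ is \'etale, $w$ then lifts uniquely to the formal completion of $\mathcal E$ along $E\setminus\{x_0\}$.

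Let $x\in S_0$, and let $t$ be an equation of its lift. The completed local ring at $x$ is $\OO'[[t]]$, with $\OO'$ unramified over $\OO_L$. Lift the expansion of $w$ to $w_0\in t^{-m_x}\OO'[[t]]$. Then $G(z,w_0)\in\pi t^{-O(m_x)}\OO'[[t]]$. Modulo a submodule of the same form, $h(z,w_0)$ and $\frac{\partial G}{\partial w}(z,w_0)$ are units times $t^{O(m_x)}$.

Newton's method therefore extends $w$ analytically to the annulus
\[0<v(t)<r_x:=1/(c_1m_x),\]
and $h$ is invertible there. The integer $c_1$ depends only on the chart. Let $\mathcal W\subset\mathcal E_L^{an}$ be the complement of the discs $v(t)\geq r_x$. Let $\mathcal W'\subset\mathcal W$ be the compact complement of the discs $v(t)>r_x/2$.

Let $C$ be the smooth completion of the curve $(\mathcal E\setminus S_0)_L\times_{\A^n}\mathcal Y_L$. It maps to $Y_L$. The function $w$ is a section over $\mathcal W$ of an \'etale map, so it embeds $\mathcal W$ as an open subset of $C^{an}$.

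Put $c=6c_1$, and let $g\equiv1$ mod $c\mathfrak m$. Write $\dv g=A-B$, with $A,B$ effective, of large degree and prime to $S_0$. By Chebotarev's theorem, their common ray class contains a closed point $P\in E\setminus\{x_0\}$. So we may assume that $\dv g=P-B$.

The section $g-1$ of $\OO(B-c\mathfrak m)$ lifts to $\mathcal E$. We get a function $\widetilde g$ whose divisor is $\widetilde P-\widetilde B$, a combination of unramified lifts of the points of $P-B$. Viewed on $\mathcal W\subset C^{an}$, this divisor pushes forward to $\cl(\dv g)$.

On the annuli $\mathcal W\setminus\mathcal W'$ we have $v(\widetilde g-1)\geq cm_xr_x/2=3$. Hence $\widetilde g$ has a $p$-th root $\gamma$ there. Use $\gamma$ to glue the trivial line bundles on $\mathcal W$ and on $C^{an}\setminus\mathcal W'$. The result is a $p$-th root of $\OO(\widetilde P-\widetilde B)$. By GAGA, $\widetilde P-\widetilde B\in p\Pic(C)$, and so $\cl(\dv g)=0$.
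\end{proof}

\begin{cor}\label{unr}
There is a smooth projective curve $C\to Y$ over $k$ such that, for every $L$, the image of $CH_0(C_L)$ in $CH_0(Y_L)/p$ contains all closed points with unramified residue field.
\end{cor}

\begin{proof}
By lemma \ref{charts} it is enough to treat the image of $\cl$ for one chart. Put $D=cH$.

Over $\overline\F_p$, choose by de Jong's theorem a smooth projective alteration of each component of $\overline Z$, on which the support of $D$ has simple normal crossings. Only finitely many classes of $H^1(Z_{\overline\F_p},\Z/p)$ vanish on the alteration. By Bertini's theorem, each non-zero one remains non-zero on some curve. Together with theorem \ref{KS}(2), this gives finitely many smooth curves mapping to $Z_{\overline\F_p}$ that detect every class bounded by $D$.

Let $Z_1\subset Z$ be the closure of their images. Add finitely many closed points to $Z_1$, so that on each component of $Z$ it supports a zero-cycle of degree one over the field of constants.

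We claim that the points over $Z_1$ generate $C(\overline Z_{\F_L},D)/p$ for every $L$. By theorem \ref{KS}(1), a character killing them is given by a class $\psi$ bounded by $D$. By Chebotarev's theorem, $\psi$ vanishes on our curves. So $\psi$ is geometrically trivial, and the added points force $\psi=0$. This proves the claim.

Outside a finite set, $Z_1$ is covered by special fibers of finitely many smooth $\OO_k$-curves in $\mathcal Y$; one lifts local equations. The remaining points lift to unramified points, whose images lie on a smooth curve in $Y$. By proposition \ref{modulus}, we may take for $C$ the disjoint union of the smooth completions over $k$ of all these curves.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Let $e_0$ be as in proposition \ref{ram}. For $1\leq r\leq e_0$, let $Y_r$ be a projective resolution of $\Sym^rX$ which is an isomorphism over the locus of distinct points. Let $\Gamma_r\subset Y_r\times X$ be the closure of the universal cycle over this locus.

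Let $x\in X_L$ be a closed point with $e(x)\leq e_0$. Let $M$ be its residue field and $M_0/L$ the maximal unramified subextension. Then $x$ defines a point $y\in Y_r(M_0)$, with $r=[M:M_0]$. The correspondence $\Gamma_r$ sends the trace of $y$ to $[x]$.

Let $C_r\to Y_r$ be given by corollary \ref{unr}. Represent the pull-back of $\Gamma_r$ by a $1$-cycle on $C_r\times X$. Its action on zero-cycles factors through the normalizations of its components. Let $C$ be the disjoint union of these normalizations, for all $r$.

Then $CH_0(C_L)\to CH_0(X_L)/p$ is surjective for every finite unramified $L$. Passing to the direct limit, the same holds for infinite $L$. The cokernel of $CH_0(C_L)\to CH_0(X_L)$ is thus $p$-divisible, which gives the assertion for all $n$.
\end{proof}

\section{Examples}

\subsection{Regular models}
Suppose that $X$ has a regular proper model $\mathcal X$. A point $x\in X(F)$ extends to $\Spec F^\circ\to\mathcal X$, and we take for $B$ the local ring at the image of the closed point. Every smooth projective surface over $k$ has such a model, by resolution of arithmetical threefolds \cite{CP}. This proves theorem \ref{cases}(1).

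\subsection{Fields of characteristic $p$}
We first prove an analogue of theorem \ref{cases}(2) in equal characteristic. An element of a regular local ring is a \emph{monomial} if it is a unit times a product of members of one regular system of parameters.

\begin{prop}\label{equal}
Let $F$ be a $p$-special field of characteristic $p$ and transcendence degree $n$ over $\F_p$, with $p>(n+1)!$. Let $A\subset F^\circ$ be a finitely generated subring and $0\neq a\in A$. Then the inclusion factors as $A\to B\to F^\circ$, where $B$ is a regular local ring algebraic over $\F_p$, the second map is local, and $a$ is a monomial in $B$.
\end{prop}

We need an invariant of linear systems. Let $\kappa$ be an infinite perfect field of characteristic $p$. Let $F_0$ be the function field of a geometrically integral $\kappa$-variety of dimension $n\geq2$, and fix $a\in F_0^\times$. A finite dimensional subspace $W\subset F_0$ is \emph{birational} if the ratios of its elements generate $F_0$. It then defines a projective model $X_W$.

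Let $Y\to X_W$ be a normal projective model and $H$ the pull-back of a hyperplane. Let $\Theta$ be the reduced support of $\dv(a)$ on $Y$. The number
\[b(W)=(K_Y+\Theta+(n+1)H)\cdot H^{n-1}\]
does not depend on $Y$. If $f:X_W\to\PP^n$ is a finite separable linear projection, then $b(W)$ is the degree of the effective divisor $\mathfrak B=f_*(\Ram(Y/\PP^n)+\Theta)$. In particular $b(W)\geq0$.

\begin{lem}\label{drop}
Let $P\in X_W(\kappa)$, and suppose that the subspace $W'\subset W$ of sections vanishing at $P$ is birational. Let $f=(t_0:\dots:t_n)$, with $t_0\in W$ and $t_1,\dots,t_n\in W'$ general. Let $e$ be the local degree of $f$ at $P$, and $\mu$ the multiplicity of $\mathfrak B$ at $O=f(P)$. Then $b(W)-b(W')\geq e$. If $e<p$, then also $b(W)-b(W')>\mu$.
\end{lem}

\begin{proof}
Let $Y$ be the normalized blow-up of $P$, with exceptional Cartier divisor $E$. The space $W'$ generates $H'=H-E$. By Bertini's theorem, the common zeros of $t_1,\dots,t_n$, as sections of $H'$, are smooth points outside $E\cup\Theta$ at which $f$ is \'etale.

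Away from these points, $Y$ maps to the blow-up $\widetilde\PP$ of $\PP^n$ at $O$. This map is quasi-finite along $E$, and $E$ is the pull-back of the exceptional divisor. Moreover $e=E\cdot H'^{n-1}$. Let $\delta$ be the order of the discriminant of $F_0$ along the exceptional divisor of $\widetilde\PP$.

Write $\Ram(Y/\PP^n)+\Theta=R_1+R_2$, where $R_2$ is the part supported on $E$. Along $E$ we have $\Ram(Y/\PP^n)=\Ram(Y/\widetilde\PP)+(n-1)E$, and the part of $\Theta$ supported on $E$ is at most $E$. The projection formula gives
\[R_1\cdot H'^{n-1}=b(W)-\mu,\qquad R_2\cdot H'^{n-1}\leq\delta+ne.\]
Since $b(W')=(R_1+R_2-(n+1)E)\cdot H'^{n-1}$, we obtain
\[b(W)-b(W')\geq\mu-\delta+e.\]
If $e<p$, the ramification along $E$ is tame, and so $\delta<e$. This proves the second assertion.

For the first, we show that $\delta$ is at most the multiplicity at $O$ of the discriminant divisor $f_*\Ram(Y/\PP^n)$. If $n=2$, the normalization of $\OO_{\PP^2,O}$ in $F_0$ is Cohen--Macaulay, hence free. A basis of it is integral along the exceptional divisor, and the inequality follows.

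If $n>2$, use affine coordinates $x_j$ centered at $O$. Restrict to the generic plane $x_j=\alpha_jx_1+\beta_jx_2$ $(j\geq3)$. On function fields this is the purely transcendental extension by the $\alpha_j$, and the order valuation at $O$ is replaced by its Gauss extension. So $\delta$ is unchanged. Away from $O$ the base change is essentially smooth, so the discriminant divisor pulls back, and its multiplicity at $O$ is unchanged. We are reduced to the case $n=2$.
\end{proof}

\begin{proof}[Proof of proposition \ref{equal}]
Let $\kappa$ be the algebraic closure of $\F_p$ in $F$. It is a union of finite fields, so we may work with algebras over $\kappa$ instead of $\F_p$. We argue by induction on $n$. If $n\leq1$, we take for $B$ the valuation ring of the fraction field of $A$. Let $n\geq2$. After enlarging $A=\kappa[z_1,\dots,z_l]$, its fraction field $F_0$ has transcendence degree $n$.

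\smallskip\noindent\underline{Step 1: a tame projection.}
Let $W^{(m)}$ be the span of the monomials of degree at most $m$ in the $z_i$. If $\epsilon$ is the degree of the projective closure of $\Spec A$, then
\[\dim W^{(m)}\sim\epsilon m^n/n!,\qquad b(W^{(m)})\sim(n+1)\epsilon m^n.\]

Fix a large $m$. The residues of the ratios of elements of $W^{(m)}$ having the same value generate a finitely generated field. By remark \ref{refine}, there is a refinement $w$ with $w(z_i)\geq0$, whose filtration $W^{(m)}=W_0\supset W_1\supset\cdots$ has one-dimensional quotients.

Call $j$ \emph{good} if the least value of $w$ on $W_j$ is attained by some $f_j\in W^{(m-1)}$. There are $\dim W^{(m-1)}$ good indices. For good $j$ we have $z_if_j\in W_j$. Hence $W_j$ is birational, and $A$ lies in the local ring of $X_{W_j}$ at the center $P_j$ of $w$.

All the $W_j$ up to the last good index are birational, and $W_{j+1}$ is the space of sections vanishing at the rational point $P_j$. By lemma \ref{drop}, the non-negative numbers $b(W_j)$ decrease in this range. Averaging, we find a good $j$, other than the last, with
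\[b(W_j)-b(W_{j+1})\leq(n+1)!<p.\]
For this $j$, lemma \ref{drop} gives $e<p$ and $\mu<p$.

Put $x_i=t_i/t_0$, so that $w(x_i)>0$. Let $\mathcal N$ be the normalization of $\kappa[x_1,\dots,x_n]$ in $F_0$, and let $\Delta\in\kappa[x]$ be an equation of $\mathfrak B$. We record three properties.
\begin{enumerate}
\item[(a)] $\mathcal N[1/\Delta]$ is \'etale over $\kappa[x]$, by purity of the branch locus.
\item[(b)] The localization of $\mathcal N$ at the center of $v$ contains $A$, and in it $a$ divides a power of $\Delta$.
\item[(c)] The geometric local degree of $\mathcal N$ at the center of $v$ is less than $p$. Indeed, this center specializes to a point over $P_j$, so the degree is at most $e$.
\end{enumerate}
After a linear change of coordinates, $\Delta(0,\dots,0,T)$ has order $\mu$ at $T=0$.

\smallskip\noindent\underline{Step 2: making $\Delta$ a monomial.}
Let $F'$ be the algebraic closure of $\kappa(x_1,\dots,x_{n-1})$ in $F$. Consider $\Delta(T)=\Delta(x_1,\dots,x_{n-1},T)\in F'^\circ[T]$. Extend $v$ and $w$ compatibly to $\overline F$. The coefficient of $T^\mu$ is a unit, and exactly $\mu$ roots have positive value under $w$. So fewer than $p$ roots $\beta$, counted with multiplicity, satisfy $v(x_n-\beta)>0$.

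If there is such a root, the residue of $x_n$ is algebraic over $\widetilde{F'}$. It is then purely inseparable over $\widetilde{F'}$, by Hensel's lemma. Thus the set of these roots is stable under conjugation over $F'$. Each of them has degree less than $p$ over the $p$-special field $F'$, and so lies in $F'$. We can write
\[\Delta(T)=\Delta_1(T)\prod_i(T-\beta_i)^{m_i},\]
with distinct $\beta_i\in F'^\circ$, with $\Delta_1\in F'^\circ[T]$, and with $v(\Delta_1(x_n))=0$. Number the roots so that $v(x_n-\beta_1)$ is maximal. Then
\[v(x_n-\beta_i)=\min\big(v(x_n-\beta_1),\,v(\beta_1-\beta_i)\big).\tag{$*$}\]

Apply the induction hypothesis to the ring generated by $x_1,\dots,x_{n-1}$, the $\beta_i$ and the coefficients of $\Delta_1$. We get $B_0\to F'^\circ$ in which $\prod_{i>1}(\beta_1-\beta_i)$ is a monomial. Let $s_1,\dots,s_r$ be the parameters dividing it, and put $s_0=T-\beta_1$. Map $B_0[T]$ to $F^\circ$ by $T\mapsto x_n$. This ring is essentially smooth over $\kappa[s_0,\dots,s_r]$.

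Choose a smooth toric modification of $\Spec\kappa[s_0,\dots,s_r]$ on which the monomial ideals $(s_0,\beta_1-\beta_i)$ become invertible. Pull it back to $B_0[T]$, and let $B_1$ be the local ring at the center of $v$. By $(*)$, each $T-\beta_i$ generates the corresponding ideal. Hence $\Delta$ is a monomial in the regular ring $B_1$. If there are no roots $\beta_i$, we simply localize $B_0[T]$.

\smallskip\noindent\underline{Step 3: Abhyankar's lemma.}
Let $B_2$ be obtained from $B_1$ by adjoining a $(p-1)!$-th root of each parameter dividing $\Delta$. It is regular, and the map to $F^\circ$ extends to its henselization $B_2^h$. Let $S$ be the local factor of $\mathcal N\otimes_{\kappa[x]}B_2^h$ that maps to $F^\circ$.

By (a) and (c), the corresponding cover of the strict henselization of $B_1$ has monodromy of order dividing $(p-1)!$. By Abhyankar's lemma \cite[XIII, \S5]{SGA}, the normalization $S'$ of $B_2^h$ in $S[1/\Delta]$ is \'etale over $B_2^h$. We have maps $\mathcal N\to S'\to F^\circ$. By (b), the localization of $S'$ at the center of $v$ receives $A$, and $a$ is a monomial in it. Descending from the henselization, we obtain $B$.
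\end{proof}

\subsection{Large residue characteristic}
In this subsection $F$ is a $p$-special extension of $\Q_p$ of transcendence degree at most $d$. We put $V=F^\circ$ and $r=2^{d+1}-1$, and we let $\kappa$ be the algebraic closure of $\F_p$ in $\widetilde F$.

\begin{lem}\label{gen}
Every finite subset of $V/p$ lies in the image of a $\kappa$-algebra \'etale over $\kappa[y_1,\dots,y_r]$.
\end{lem}

\begin{proof}
Let $z_1,\dots,z_l\in V$. In the completion $\widehat F$, let $k_1$ be the closure of the maximal unramified extension of $\Q_p$ in $F$. Let $\OO$ be its ring of integers. Let $W^{(m)}\subset\widehat F$ be the $k_1$-span of the monomials of degree at most $m$ in the $z_i$. Its dimension $N_m$ is eventually a polynomial in $m$ of degree at most $d$.

Fix a large $m$. Choose a refinement $w$ with $w(z_i)\geq0$, which filters $W^{(m)}$ by $\OO$-lattices $W_j$ $(j\in\Z)$ with quotients of length one. Then $W_{j+N_m}=pW_j$. The products $W_j^2$ are lattices in $W^{(2m)}$, so
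\[\sum_{0\leq j<N_m}\mathrm{length}(W_j^2/W_{j+1}^2)=2N_{2m}.\]
For $N_{m-1}$ of these indices, the least value on $W_j$ is attained by some $f_j\in W^{(m-1)}$. As $\lim 2N_{2m}/N_{m-1}\leq2^{d+1}$, one such index has $\mathrm{length}(W_j^2/W_{j+1}^2)\leq r+1$.

The ring $R=\OO[W_j/f_j]$ contains the $z_i$. The set $W_{j+1}/f_j$ generates a maximal ideal $\mathfrak m$ with residue field $\kappa$, and $R_{\mathfrak m}\subset\widehat F^\circ$. Division by $f_j^2$ gives a surjection $W_j^2/W_{j+1}^2\to R/\mathfrak m^2$. Thus $\dim_\kappa\mathfrak m/\mathfrak m^2\leq r$. Near $\mathfrak m$, the ring $R/p$ is therefore unramified over $\kappa[y_1,\dots,y_r]$, hence a quotient of an \'etale algebra.
\end{proof}

For a valued field of characteristic zero, let $\mathfrak a$ denote the ideal $\{v\geq1/2\}$.

\begin{lem}\label{frob}
There is a finite extension $E/F$ such that the Frobenius of $\overline F^\circ/\mathfrak a$ maps $E^\circ/\mathfrak a$ onto $V/\mathfrak a$.
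\end{lem}

\begin{proof}
Put $\eta=1/(4p(r+2))$. Starting with $E=F$, we consider extensions $E/F$ of degree $p^j$, with $j\leq r+1$, having a basis $(e_\alpha)$ such that $e_\alpha^p\in F$ and
\[v\Big(\sum c_\alpha e_\alpha\Big)\leq\min_\alpha v(c_\alpha e_\alpha)+j\eta\qquad(c_\alpha\in F).\]
For $y=\sum c_\alpha e_\alpha\in E^\circ$ we then have $v(y^p-\sum c_\alpha^pe_\alpha^p)\geq1-pj\eta\geq3/4$. So Frobenius maps $E^\circ/\mathfrak a$ into $V/\mathfrak a$.

We claim that $j\leq r$. The value group of $F$ is dense, so we may assume that $0\leq v(e_\alpha)\leq\eta$. By lemma \ref{gen}, the $e_\alpha^p$ are, modulo $p$, combinations of $p^r$ fixed elements with $p$-th powers as coefficients. If $j=r+1$, there is thus a relation $\sum c_\alpha^pe_\alpha^p\in pV$, with all $c_\alpha\in V$ and one of them a unit. This gives
\[1/p\leq v\Big(\sum c_\alpha e_\alpha\Big)\leq(r+2)\eta,\]
which is false.

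It remains to show that $j$ can be increased if Frobenius is not onto. Let $z\in V$ be outside its image. Then $\rho=\sup_{y\in E}v(z-y^p)\leq1/2$. Choose $y_0\in E^\circ$ with $v(z-y_0^p)>\rho-\eta$. Choose $t\in F$ with $v(t-z+y_0^p)\geq3/4$, and let $\theta^p=t$.

For $y\in E^\circ$, the elements $(\theta-y)^p$ and $z-(y_0+y)^p$ agree up to value $3/4$. It follows that
\[v(\theta-y)\leq\min(v(\theta),v(y))+\eta/p\qquad\text{for all }y\in E.\]
In particular $E(\theta)/E$ has degree $p$. Polynomials of degree less than $p$ split over the $p$-special field $E$. So, by multiplicativity of the Gauss valuation,
\[v\Big(\sum_{i<p}a_i\theta^i\Big)\leq\min_i v(a_i\theta^i)+\eta\qquad(a_i\in E).\]
The basis $(e_\alpha\theta^i)$ of $E(\theta)$ has the required properties for $j+1$.
\end{proof}

\begin{cor}\label{tilt}
There is a complete $p$-special field $F^\flat$ of characteristic $p$ with an isomorphism $F^{\flat\circ}/\{v\geq1/2\}\simeq V/\mathfrak a$ preserving values.
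\end{cor}

\begin{proof}
Iterating lemma \ref{frob}, we get a tower $F=F_0\subset F_1\subset\cdots$. Let $V^\flat=\varprojlim F_n^\circ/\mathfrak a$, the limit being taken along Frobenius. It is a closed subring of the valuation ring $\varprojlim\overline F^\circ/\mathfrak a$. It surjects onto $V/\mathfrak a$, with kernel $\{v\geq1/2\}$.

Let $a,b\in V^\flat$ with $b\neq0$ and $v(a)\geq v(b)$. For large $n$, the $n$-th component of $a/b$ agrees with an element of $F_n^\circ$ up to value $1/2-v(b)/p^n\geq1/4$. Taking $p$-th powers, we see that its $(n-1)$-st component lies in $F_{n-1}^\circ/\mathfrak a$. So $a/b\in V^\flat$, and $V^\flat$ is a valuation ring. It has the same residue field and value group as $V$.
\end{proof}

\begin{prop}\label{mixed}
Suppose that $p>(2^{d+1})!$. For every $\Z_p$-subalgebra $A\subset V$ of finite type, the inclusion factors as $A\to B\to V$, where $B$ is a regular local ring algebraic over $\Z_p$ and the second map is local.
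\end{prop}

\begin{proof}
Choose $\tau\in V$ with $0<v(\tau)\leq1/4$. All localizations below are taken at the center of the given map to $V$.

\smallskip\noindent\underline{Step 1: the problem modulo $\tau^2$.}
Let $\overline A$ be an $\F_p$-algebra of finite type with a map to $V/\tau^2$, and let $T\in\overline A$ map to $\tau$. We claim that the map factors as
\[\overline A\to\overline Q/\mu^2\to V/\tau^2,\qquad T\mapsto\mu,\]
where $\overline Q$ is a regular local ring algebraic over $\F_p$ and the second map is local.

By lemma \ref{gen}, corollary \ref{tilt} and Hensel's lemma, the images of $T$ and of generators of $\overline A$ lift to a subfield $F'\subset F^\flat$ of transcendence degree at most $r$. We may take $F'$ algebraically closed in $F^\flat$. Let $\tau'$ be the lift of $\tau$.

Each relation of $\overline A$ takes a value divisible by $\tau'^2$ in $F'^\circ$. Since $p>(r+1)!$, proposition \ref{equal} applies to the ring generated by the lifts and by these quotients. This proves the claim.

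\smallskip\noindent\underline{Step 2: lifting.}
We consider rings $B=P/(p-T^2U)$ with a local map to $V$. Here $P$ is local and essentially smooth over $\Z_p$, we have $T,U\in P$, and $T\mapsto\tau$. Such a ring is regular. Let $\Sigma\subset P$ be a finite set mapping into $\tau^2V$. We claim that there is a map $B\to B'$ over $V$, to a ring of the same kind, such that $\Sigma\subset T^2B'$.

Step 1 gives a map $P/(p,T^2,\Sigma)\to\overline Q/\mu^2$. Lift $\overline Q$ to an essentially smooth local $\Z_p$-algebra $Q$, and lift $\mu$ to $Q$. By Hensel's lemma, $Q\to V/\tau^2$ lifts to $Q\to V$. The image of $\mu$ generates $\tau V$.

Let $(X_i)$ be \'etale coordinates on $P$, and let $x_i\in Q$ lift their images. Define $\Z_p[X]\to Q[y]$ by $X_i\mapsto x_i+\mu^2y_i$. For a unique choice of values $y_i\in V$, this is compatible with the maps to $V$. Let $P'$ be the localization of $P\otimes_{\Z_p[X]}Q[y]$. It is essentially smooth over $\Z_p$.

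Modulo $(p,\mu^2)$, the given map $P\to\overline Q/\mu^2$ defines a section of this essentially \'etale $Q[y]$-algebra, passing through the center. Hence in $P'$ we have $\Sigma\subset(p,\mu^2)$ and $T\equiv\mu$ mod $(p,\mu^2)$. In $B'=P'/(p-T^2U)$, the last congruence shows that $T$ and $\mu$ differ by a unit. Therefore $\Sigma\subset T^2B'$.

Repeating this, we can make finitely many elements of $\ker(B\to V)$ divisible by any given power of $T$.

\smallskip\noindent\underline{Step 3: Newton's method.}
Write $A=\Z_p[X]/I$. As $A[1/p]$ is generically smooth, there are $G_1,\dots,G_c\in I$, a $c\times c$ submatrix $J$ of their Jacobian matrix, and a polynomial $\Delta'$, such that
\[\Delta=\det J\notin I,\qquad\Delta'\notin I,\qquad\Delta'I\subset(G_1,\dots,G_c).\]
Choose $n$ such that $\Delta\Delta'$ divides $\tau^n$ in $V$.

Start from the localization of $\Z_p[X,Y,T,U]/(p-T^2U)$, with $Y\mapsto\tau^n/\Delta\Delta'$. By step 2 we reach a ring $B$ in which the $G_i$ and $\Delta\Delta'Y-T^n$ are divisible by $T^{2n+2}$. In particular $\Delta$ divides $T^n$.

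Replace $X$ by $X+T^{n+1}Z$ in the $c$ variables belonging to $J$. Then
\[G(X+T^{n+1}Z)=G(X)+T^{n+1}JZ+T^{2n+2}R(Z),\]
where $R$ has order at least two in $Z$. This vanishes if
\[Z+\frac{T^{n+1}}{\Delta}\,\mathrm{adj}(J)\Big(\frac{G(X)}{T^{2n+2}}+R(Z)\Big)=0.\]
The last system has the solution $Z=0$ in $V$, and it is \'etale over $B$ at the center of that solution. Let $B'$ be the resulting regular local ring.

In $B'$ the $G_i$ vanish at $X+T^{n+1}Z$. The polynomial $\Delta'$ does not, since its image in $V$ is non-zero. As $B'$ is a domain, all of $I$ vanishes. This gives $A\to B'\to V$.
\end{proof}

\begin{proof}[Proof of theorem \ref{cases}(2)]
Choose affine coordinates in which $x\in X(F)$ is integral. Apply proposition \ref{mixed} to the $\OO_k$-algebra they generate.
\end{proof}

\section{The strictly local Case}

\begin{proof}[Proof of corollary \ref{strict}]
The variety $X$ descends to a finite extension $k$ of $\Q_p$ with $K=k^{nr}$. Apply theorems \ref{cases} and \ref{main}, with $L=K$.
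\end{proof}

We end with two consequences for the finite layers of $k^{nr}/k$. For an abelian group $A$ we write $\widehat A=\varprojlim A/p^n$.

\begin{cor}
Let $p$ be odd, and let $X/k$ be as in theorem \ref{cases}.
\begin{enumerate}
\item There is a constant $c$ such that $|CH_0(X_L)/p^n|\leq p^{cn[L:k]}$ for all $n$ and all finite unramified $L/k$.
\item Let $k_\infty=\bigcup k_m$ be the unramified $\Z_p$-extension of $k$, with Galois group $\Gamma$. Then the inverse limit $\varprojlim_m\widehat{CH_0(X_{k_m})}$ along the trace maps is a finitely generated $\Z_p[[\Gamma]]$-module.
\end{enumerate}
\end{cor}

\begin{proof}
By theorem \ref{main} and compactness, it suffices to prove both statements for the curve $C$. Let $J=\Pic^0_{C/k}$ and $g=\dim J$. The group $CH_0(C_L)$ is an extension of a free group of bounded rank by a subgroup of finite index in $J(L)$.

The group $J(L)$ is the product of $\Z_p^{g[L:\Q_p]}$ and a finite group with at most $2g$ generators. This proves (1).

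For (2), the Kummer map embeds $\varprojlim\widehat{J(k_m)}$ in $\varprojlim H^1(k_m,T_pJ)$. By local duality, the latter is dual to $H^1(k_\infty,J^\vee[p^\infty])$. The $\Gamma$-invariant $p$-torsion of this group is finite, by the inflation-restriction sequence. Nakayama's lemma completes the proof.
\end{proof}

\end{document}
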